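\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\title[The unstable Adams-Novikov spectral sequence and the slice tower]{The unstable Adams-Novikov spectral sequence and the slice tower of a motivic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exs}[thm]{Examples}
\newtheorem{IntroRem}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
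\newcommand{\sI}{{\mathcal I}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\MGL}{{\rm MGL}}
\newcommand{\MU}{{\rm MU}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\fib}{\operatorname{fib}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
Levine identified the slice spectral sequence of the motivic sphere spectrum, over an algebraically closed field of characteristic zero, with the Adams-Novikov spectral sequence. We prove that the identification holds before stabilization. For $a>n\ge1$, the Betti realization of the slice tower of the motivic sphere $S^{a,n}$ gives the unstable Adams-Novikov spectral sequence of $S^a$ if and only if $|a-2n|\le 1$. In that case we also compute all the unstable slices. The result is integral, and holds as well for flag varieties and Stiefel varieties. Levine's theorem is its stable range.
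\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Over an algebraically closed field of characteristic zero, Voevodsky's slice tower gives a spectral sequence for the weight zero homotopy groups of the motivic sphere spectrum. Levine \cite[theorem 1]{LevineAN} proved that this is the Adams-Novikov spectral sequence, up to a change of indices. His theorem has been developed in several directions. The completed cellular category over $\CC$ has a topological model \cite{GIKR, Pst}, and Emming \cite{Emming} has determined the slice spectral sequences, in all weights, of the motivic analogs of classical spectra. Burklund, Hahn and Senger \cite{BHS} treat the real numbers. Bachmann, Burklund and Xu \cite{BBX} treat fields of small cohomological dimension, and compute the completed stable stems of a large class of fields.

All of these results concern spectra. However, both spectral sequences in Levine's theorem are stabilizations of unstable ones. We show here that the unstable spectral sequences already agree, and we determine exactly for which spheres they do so.

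On the topological side, put $GZ=\Omega^\infty(\MU\wedge Z)$ for a simply connected pointed space $Z$. The {\em unstable Adams-Novikov spectral sequence} of Bendersky, Curtis and Miller \cite{BCM},
\[
E_2^{s,t}(Z)=\pi^s\pi_tG^{\bullet+1}Z\Longrightarrow\pi_{t-s}Z,
\]
is the Bousfield-Kan spectral sequence of the cosimplicial space $G^{\bullet+1}Z$.

On the motivic side, write $S^{a,n}=S^{a-n}\wedge\G_m^{\wedge n}$. Let $L_w$ be the localization of motivic spaces over a field $k$ which inverts the projections $S^{w+1,w}\times U\to U$, for $U$ smooth. The {\em slice tower} of a pointed connected motivic space $X$ is
\[
X\to\ldots\to L_{w+1}X\to L_wX\to\ldots\to L_1X,
\]
and we set $f_wX=\fib(X\to L_wX)$ and $s_wX=\fib(L_{w+1}X\to L_wX)$. Unstable slice towers were introduced by Pelaez \cite{Pelaez}; we use the localizations of Asok, Bachmann and Hopkins \cite{ABH}. For a connected infinite loop space $X=\Omega^\infty E$, one recovers Voevodsky's tower (lemma~\ref{lem:Eff}). For $i\ge m$ we write $\pi_{i,m}(X)(k)=[S^{i,m},X]$.

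\begin{IntroThm}\label{thm:Main}
Let $k$ be an algebraically closed field of characteristic zero. Let $X=S^{a,n}$, where $a>n\ge1$ and $a=2n+b$ with $b=\pm1$. Then the slice spectral sequence
\[
E_1^{p,q}(AH)=\pi_{-p-q,n}(s_pX)(k)\Longrightarrow\pi_{-p-q,n}(X)(k)
\]
is strongly convergent, and there are isomorphisms
\[
\gamma_r^{p,q}:E_r^{p,q}(AH)\to E_{2r+1}^{3p+q+b,\,2p+b}(S^a),\qquad r\ge1,
\]
each induced by the preceding one, which carry $d_r$ to $d_{2r+1}$. Moreover, $\pi_{i,n}(X)(k)\cong\pi_iS^a$ for all $i\ge n$.
\end{IntroThm}

For $b=-1$ we have $X\simeq\A^n\setminus\{0\}$. Comparisons between the homotopy groups of this variety and those of $S^{2n-1}$ were known in low degrees or in a range of degrees \cite{AF, GW, LY}.

Theorem~\ref{thm:Main} rests on a description of the tower which does not require $k$ to be algebraically closed. Let $k$ be a subfield of $\CC$, let $\Re$ be the Betti realization, and let $K(A(p),i)$ be the motivic space representing $H^i(-,A(p))$. We say that $X$ is {\em of Adams-Novikov type $b$} if $E_2^{s,t}(\Re X)=0$ for $t\not\equiv b$ mod $2$, and if the following hold.
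\begin{enumerate}
\item[(i)] For each $p\ge1$ there is an equivalence of motivic spaces over $k$
\[
s_pX\simeq\prod_sK\bigl(E_2^{s,2p+b}(\Re X)(p),\,2p+b-s\bigr).
\]
\item[(ii)] The spectral sequence $E_1^{p,q}=\pi_{-p-q}\Re s_pX$ of the tower $\Re L_\bullet X$ admits isomorphisms $E_r^{p,q}\cong E_{2r+1}^{3p+q+b,\,2p+b}(\Re X)$, $r\ge1$, each induced by the preceding one, which carry $d_r$ to $d_{2r+1}$.
\end{enumerate}
For the sphere $S^{a,n}$, the bottom class forces $b=a-2n$.

\begin{IntroThm}\label{thm:Spheres}
Let $k$ be a subfield of $\CC$ and let $a>n\ge1$. Then $S^{a,n}$ is of Adams-Novikov type $a-2n$ if and only if $|a-2n|\le1$. In all other cases, {\rm (ii)} fails already for $r=1$.
\end{IntroThm}

The method is not limited to spheres. Call a motivic space {\em pure} if its reduced integral motive is a sum of Tate motives $\ZZ(w)[2w]$, $w\ge1$, with finitely many summands of each weight. We also need a nilpotence condition, called {\em admissibility} (definition~\ref{Def:Adm}). It holds for every simply connected $X$ with $L_2X\simeq *$. Projective spaces, Grassmannians, all flag varieties of $\SL_n$, and the spaces $B{\rm GL}_n$ and $B\SL_n$ are pure and admissible.

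\begin{IntroThm}\label{thm:Pure}
Let $k$ be a subfield of $\CC$.\\
1. Every pure admissible space $X$ is of Adams-Novikov type $0$, and there is a natural equivalence of towers
\[
\Re L_wX\simeq\Tot\tau_{<2w}G^{\bullet+1}\Re X.
\]
2. The Stiefel varieties $\SL_n/\SL_m$, $1\le m<n$, are of Adams-Novikov type $-1$.
\end{IntroThm}

\begin{IntroRem}
Below weight $2n$, the slice tower of $S^{a,n}$ is obtained from that of the sphere spectrum by applying $\Omega^\infty\Sigma^{a,n}$ (lemma~\ref{lem:FirstUnstable}). The unstable Adams-Novikov spectral sequence likewise stabilizes as $a$ grows. Thus, on any finite set of indices, Levine's theorem is the case $n\gg0$ of theorem~\ref{thm:Main}.
\end{IntroRem}

\begin{IntroRem}
The varieties and spheres above are defined over $\QQ$, so by base change formula (i) gives their slices over every field of characteristic zero. We do not treat positive characteristic. The case $b=0$ has to be left out of theorem~\ref{thm:Main}: by (i), $s_{2n}S^{2n,n}$ has a factor $K(\ZZ(2n),4n-1)$, which contributes the groups $H^*(k,\ZZ(n))$ in weight $n$.
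\end{IntroRem}

The plan of the proof is taken from \cite{LevineAN}: we apply the slice tower termwise to the resolution by algebraic cobordism, realize, and use d\'ecalage. For spaces this resolution is not additive, so both its convergence and the computation of its terms require other arguments. The computation of the terms amounts to Hopkins' {\em Wilson space hypothesis}. Both that statement and the idea of comparing motivic and topological spaces through their unstable Adams-Novikov resolutions belong to the program of Asok, Fasel and Hopkins \cite{AFH}. Bachmann and Hopkins mention related work in characteristic zero in \cite[\S1]{BH}, which we have not seen. Lacking a reference, we prove the form of the hypothesis that we need, and claim no priority for it.

Following \cite{LevineAN}, we put the main arguments first, in section~\ref{sec:AN}, and supply the technical results afterwards. Section~\ref{sec:Tower} develops the slice tower of a space from the suspension theorem of \cite{ABH}. In section~\ref{sec:Descent} we show that the cobordism resolution computes each stage of the tower. Section~\ref{sec:Wilson} deals with the terms of the resolution, and section~\ref{sec:Res} contains the topology needed for odd spheres. Sections \ref{sec:Tower}--\ref{sec:Res} do not depend on section~\ref{sec:AN}.

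\section{The unstable Adams-Novikov spectral sequence}\label{sec:AN}
Unless we say otherwise, $k$ is a subfield of $\CC$. We work with $\infty$-categories, and spaces are pointed. A motivic space or spectrum is {\em $c$-connective} if its homotopy sheaves vanish below degree $c$; for spectra this refers to Morel's homotopy $t$-structure. The functors $\Sigma^\infty$, $\Omega^\infty$ and $Q=\Omega^\infty\Sigma^\infty$ are formed with respect to $\PP^1$. For a motivic spectrum $E$ we have Voevodsky's $f_wE$ and $s_wE$, and $f_{<w}E$ is the cofiber of $f_wE\to E$. For a motivic space $X$, put $GX=\Omega^\infty(\MGL\wedge X)$.

A {\em free module} is a sum of $\MGL$-modules $\Sigma^{2w,w}\MGL$, $w\ge1$, with finitely many summands of each weight. A {\em Tate slice} of weight $w\ge1$ is a motivic Eilenberg-MacLane spectrum $\Sigma^{w,w}HC$, where $C$ is a perfect complex of abelian groups with homology in degrees $\ge1$. The main inputs from the later sections are these.
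\begin{enumerate}
\item[(A)] $\Re$ preserves fiber sequences with connected base. It commutes with $\Omega^\infty$ on Tate slices. The functor $\Omega^\infty$ is fully faithful on the spectra $\Sigma^{2w,w}HA$, for fixed $w\ge1$ and $A$ free of finite rank (lemmas~\ref{lem:Bar} and \ref{lem:Slices}).
\item[(B)] If $X$ is admissible, then $L_wX\simeq\Tot L_wG^{\bullet+1}X$ (proposition~\ref{prop:Descent}).
\item[(C)] If $X$ is pure, then $\MGL\wedge X$ is free. If $E$ is free, then $\Omega^\infty E$ is pure, $\Re\Omega^\infty E\simeq\Omega^\infty\Re E$, and $\Re L_w\Omega^\infty E\simeq\tau_{<2w}\Omega^\infty\Re E$ (proposition~\ref{prop:Wilson}).
\end{enumerate}

We also use Levine's d\'ecalage theorem \cite[proposition 6.3]{LevineAN}. Let $V^\bullet$ be a cosimplicial space which is a double loop object. The tower $t\mapsto\Tot\tau_{\ge t}V^\bullet$, or equivalently the tower $t\mapsto\Tot\tau_{<t}V^\bullet$, has a spectral sequence with first page $\pi^s\pi_tV^\bullet$. The theorem identifies its $r$th page, differential included, with the $(r+1)$st page of the Bousfield-Kan spectral sequence. In our applications all nonzero terms have $t-s\ge2$, so we lose nothing by looping twice. In addition, $\pi_tV^\bullet$ will vanish unless $t=2p+b$ for a fixed $b$. The differential $d_r$ of the tower $p\mapsto\Tot\tau_{<2p+b}V^\bullet$ is then the Bousfield-Kan differential $d_{2r+1}$. Since $t-s=-p-q$ means $s=3p+q+b$, we obtain
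\begin{equation}\label{eqn:Dec}
E_r^{p,q}\bigl(\Tot\tau_{<2*+b}V^\bullet\bigr)\cong E_{2r+1}^{3p+q+b,\,2p+b}(V^\bullet).
\end{equation}

The following lemma will let us commute $\Re$ with $\Tot$.

\begin{lem}\label{lem:Finite}
Let $X$ be pure, and put $A_p^\bullet=\pi_{2p}G^{\bullet+1}\Re X$. The normalized complex $NA_p$ consists of free abelian groups of finite rank, and $N^sA_p=0$ for $s\ge p$.
\end{lem}

\begin{proof}
By (C), each $\MU\wedge G^s\Re X$ is a free $\MU$-module of finite type on classes of positive even degree. This gives the first assertion.

Let $a_p(s)$ be the rank of $A^s_p=\widetilde{\MU}_{2p}(G^s\Re X)$, and let $h_p(s)$ be the rank of $H_{2p}(G^s\Re X)$. Then $a_p-h_p$ is a linear combination of the $h_v$ with $1\le v<p$. We show by induction on $p$ that $h_p$ and $a_p$ are polynomials in $s$ of degree at most $p-1$. The rational homology of $G^{s+1}\Re X$ is the symmetric algebra on its rational homotopy, so
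\[
h_p(s+1)=a_p(s)+\sum\prod_v\binom{a_v(s)+m_v-1}{m_v},
\]
where the sum runs over all $(m_v)$ with $\sum vm_v=p$ and $\sum m_v\ge2$. Each product has degree at most $\sum m_v(v-1)\le p-2$. Thus $h_p(s+1)-h_p(s)$ is a polynomial of degree at most $p-2$, and is zero if $p=1$. This completes the induction. The lemma follows, as $a_p(s)=\sum_j\binom sj\operatorname{rank}N^jA_p$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:Pure}]
For (1), put $Z=\Re X$. By (C), the adjunction defining $G$ restricts to an adjunction between pure spaces and free modules, and $\Re$ commutes with both of its functors. Therefore
\[
\Re G^{\bullet+1}X\simeq G^{\bullet+1}Z,\qquad \Re L_wG^{\bullet+1}X\simeq\tau_{<2w}G^{\bullet+1}Z,
\]
naturally in $X$ and $w$. The coaugmentation now gives a natural map of towers
\begin{equation}\label{eqn:Towers}
\Re L_wX\to\Tot\tau_{<2w}G^{\bullet+1}Z.
\end{equation}

The $p$th slice of the free module $\MGL\wedge G^sX$ is $\Sigma^{2p,p}HA_p^s$. By lemma~\ref{lem:Eff}(3), it follows that $s_pG^{s+1}X\simeq K(A_p^s(p),2p)$. The zeroth coface map of $G^{\bullet+1}X$ is not an infinite loop map. Nevertheless, the full faithfulness in (A) shows that the whole cosimplicial space $s_pG^{\bullet+1}X$ comes from a cosimplicial abelian group, and realization identifies this group with $A_p^\bullet$. Using (B) and lemma~\ref{lem:Finite}, we find
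\begin{equation}\label{eqn:Slice}
s_pX\simeq\Tot K(A_p^\bullet(p),2p)\simeq\Omega^\infty\sigma,\qquad\sigma=\Sigma^{2p,p}H(NA_p),
\end{equation}
and $\sigma$ is a Tate slice. A complex of abelian groups is quasi-isomorphic to its cohomology, so this proves (i).

On the $p$th layers, \eqref{eqn:Towers} is the canonical map $\Re\Omega^\infty\sigma\to\Omega^\infty\Re\sigma$. By (A) this is an equivalence of connected spaces. Hence \eqref{eqn:Towers} is an equivalence, by induction on $w$, and (ii) follows from \eqref{eqn:Dec}.

For (2), $X=\SL_n/\SL_m$ is the fiber of $B\SL_m\to B\SL_n$. By proposition~\ref{prop:Adm}, the functors $L_w$ and $s_p$ preserve this fiber sequence. Put
\[
F^\bullet=\fib\bigl(G^{\bullet+1}B\SU(m)\to G^{\bullet+1}B\SU(n)\bigr).
\]
According to proposition~\ref{prop:Odd}, the map in parentheses is termwise injective on homotopy groups, and the Bousfield-Kan spectral sequence of $F^\bullet$ is $E_r(\Re X)$ for $r\ge2$. Taking fibers in \eqref{eqn:Towers} and \eqref{eqn:Slice} therefore gives
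\[
\Re L_wX\simeq\Tot\tau_{<2w-1}F^\bullet,\qquad s_pX\simeq\Omega^\infty\Sigma^{2p-1,p}H(N\pi_{2p-1}F^\bullet).
\]
Together with \eqref{eqn:Dec}, this proves (i) and (ii) with $b=-1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:Spheres}]
Put $b=a-2n$. The sphere $S^{2n,n}$ is pure and admissible (examples~\ref{exs:Adm}), and $S^{2n-1,n}\simeq\SL_n/\SL_{n-1}$. So the cases $b=0,-1$ are contained in theorem~\ref{thm:Pure}.

Let $b=1$ and $X=S^{2n+1,n}$. Then $\Omega X$ is admissible, and $L_w\Omega X\simeq\Omega L_wX$ by proposition~\ref{prop:Adm}. Being the James construction on $S^{2n,n}$, it has reduced motive $\bigoplus_{j\ge1}\ZZ(jn)[2jn]$, so theorem~\ref{thm:Pure} applies to it. By proposition~\ref{prop:Odd}, there is an isomorphism of spectral sequences $E_r^{s,t-1}(\Omega S^{2n+1})\cong E_r^{s,t}(S^{2n+1})$. This gives (ii), and it gives (i) after looping once. For $p\ge2$ the resulting equivalence deloops, by proposition~\ref{prop:Tame} and lemma~\ref{lem:Slices}(2). For $p=1$, the slice is trivial if $n\ge2$ and is $K(\ZZ(1),3)$ if $n=1$.

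Now we prove the converse. For $a$ odd and $1\le j\le n$, consider
\[
e(a,n,j)=\prod_i|\pi_i\Re s_{n+j}S^{a,n}|^{(-1)^i}.
\]
We shall see that the groups involved are finite and almost all zero. If $j<n$, lemma~\ref{lem:FirstUnstable}(1) shows this, and shows that $e(a,n,j)$ is a number $e_j$ depending only on $j$. By the cases $b=\pm1$ already proved, $e(2n+1,n,n)$ and $e(2n+1,n+1,n)$ are both computed from the finite groups $E_2^{*,4n+1}(S^{2n+1})$. Hence $e(2n+1,n,n)=e_n$. For odd $a\ge n+2$, lemma~\ref{lem:FirstUnstable}(2) gives a fiber sequence
\[
K(\ZZ/2,2a-1)\to\Re s_{2n}S^{a,n}\to\Omega^2\Re s_{2n}S^{a+2,n}.
\]
This propagates the finiteness upwards and downwards from $a=2n+1$, and yields $e(a+2,n,n)=2e(a,n,n)$. Thus
\begin{equation}\label{eqn:Euler}
e(a,n,n)=2^{(b-1)/2}e_n\qquad\text{for $a$ odd, }a\ge n+2.
\end{equation}

Suppose that (ii) holds for $S^{a,n}$ with $r=1$, and that $a=2m-1$ is odd. Since (ii) also holds for $S^{2m-1,m}$, we have $e(a,n,j)=e(a,m,j)$ for $j\le\min(m,n)$. If $b\ge3$, then $n<m$, and $j=n$ gives $2^{(b-1)/2}e_n=e_n$. If $b\le-3$, then $3\le m<n$, and $j=m$ gives $e_m=e_m/2$. Both are absurd.

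Suppose finally that $a$ is even. By proposition~\ref{prop:Odd}(3), $E_2^{*,t}(S^a)\otimes\QQ$ is nonzero exactly for $t=a$ and $t=2a$. If $b<0$, then $t=2a$ corresponds to the weight $p=2n+b/2$. This lies strictly between $n$ and $2n$, so $\Re s_pS^{a,n}$ has finite homotopy groups, and (ii) fails. If $b>0$, we use the fiber sequence
\[
K(\ZZ,2a-1)\to\Re s_{2n}S^{a,n}\to\Omega\Re s_{2n}S^{a+1,n}
\]
of lemma~\ref{lem:FirstUnstable}(2). We have just seen that its base has finite homotopy groups, so $\pi_{2a-1}\Re s_{2n}S^{a,n}$ has rank one. The corresponding value $t=a+2n$ is neither $a$ nor $2a$, and (ii) fails again.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:Main}]
Assume first that $k\subset\CC$, and write $\Gamma Y=\Map_*(S^{n,n},Y)$. Realization gives a map of towers
\begin{equation}\label{eqn:Gamma}
\Gamma L_wX\to\Omega^n\Re L_wX.
\end{equation}
We examine its layers with theorem~\ref{thm:Spheres}. The slices $s_pX$ are trivial for $p<n$. We have $s_nX=K(\ZZ(n),a)$, and both layers are $K(\ZZ,a-n)$, with matching generators. For $p>n$ the groups $E_2^{*,2p+b}(S^a)$ are finite, so $s_pX=\Omega^\infty\sigma$ for a torsion Tate slice $\sigma$ of weight $p$. Here $\Gamma s_pX\to\Omega^n\Re s_pX$ is an equivalence, by (A) and Levine's comparison theorem, recalled as (R5) below. All the layers are connected, so \eqref{eqn:Gamma} is an equivalence. Theorem~\ref{thm:Spheres} now provides the isomorphisms $\gamma_r^{p,q}$.

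The connectivity of $\Gamma f_wX$ tends to infinity with $w$, by lemma~\ref{lem:Conv}. So does that of $\Re f_wX$, by proposition~\ref{prop:Adm} and lemma~\ref{lem:Eff}(1). Hence the spectral sequence converges strongly, and $\Gamma X\simeq\Omega^nS^a$.

An arbitrary $k$ is the filtered union of its countable algebraically closed subfields $k'$. The slice tower commutes with extension of the base field, since such an extension preserves connectivity, homotopy sheaves and their contractions, and $L_w$-equivalences. The homotopy groups over $k$ are the colimits of those over the fields $k'$. Each $k'$ embeds in $\CC$, so by what we have proved, $\overline\QQ\subset k'$ induces equivalences on $\Gamma X$ and on the tower $\Gamma L_\bullet X$. The same then holds for $\overline\QQ\subset k$.
\end{proof}

\begin{rem}
The same argument handles every weight $m\ge n$. The slices $s_pX$ with $p<m$ are invisible to $\Map_*(S^{m,m},-)$, and the others are compared with their realizations as above. Thus, for $X$ and $k$ as in theorem~\ref{thm:Main} and $i\ge m$,
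\[
\pi_{i,m}(X)(k)\cong\pi_i\Tot\tau_{\ge2m+b}G^{\bullet+1}S^a.
\]
This is an unstable and integral counterpart of the description of the $\CC$-motivic stable stems in \cite{GIKR}.
\end{rem}

\section{The slice tower of a motivic space}\label{sec:Tower}

\subsection{Recollections}
A motivic space is {\em $w$-effective} if it is connected and $L_wX\simeq*$. A {\em $w$-slice} is a spectrum $\sigma$ with $\sigma\simeq s_w\sigma$. A spectrum $E$ is {\em torsion} if $E\otimes\QQ=0$. We write $M(X)=H\ZZ\wedge X_+$ and $\tilde M(X)=H\ZZ\wedge X$. We use the following results.

\smallskip\noindent{\bf (R1)} The functors $f_w$, $s_w$ and $f_{<w}$ on spectra preserve colimits and $c$-connectivity. The $w$-effective $c$-connective spectra are generated under colimits and extensions by the $\Sigma^{w+c,w}\Sigma^\infty U_+$ with $U$ smooth \cite{Bachmann}. Their realizations are therefore $(w+c)$-connective. We have $s_0\mS=s_0\MGL=H\ZZ$ and $s_w\MGL=\Sigma^{2w,w}H\pi_{2w}\MU$, and $f_w\MGL$ is $w$-connective \cite[\S8]{Hoyois}. The realization of $f_w\MGL$ is $\tau_{\ge2w}\MU$ \cite[lemma 2.2]{LevineAN}. Every $w$-slice $\sigma$ is an $\MGL$-module, since $\sigma\simeq f_{<w+1}(\MGL\wedge\sigma)$. For $j>0$, $s_j\mS=\Sigma^{2j,j}HC_j$, where $C_j$ is a perfect complex with finite homology groups \cite{LevineComp}.

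\smallskip\noindent{\bf (R2)} (Morel \cite[chapter 6]{Morel}.) Motivic localization of Nisnevich sheaves preserves connectivity. The classifying sheaf of a connected group in motivic spaces is a motivic space. If $X$ is connected, then so is its $\G_m$-loop space, whose homotopy sheaves are the contractions $(\pi_iX)_{-1}$. In particular, for connected $X$ the space $\Omega^r\Sigma^rX$ is the motivic localization of the same construction in sheaves. So the models of James and May, and the simplicial suspension theorem, are available.

\smallskip
By (R2), a connected space $X$ is $L_w$-local if and only if $(\pi_iX)_{-w}=0$ for all $i\ge1$. The functor $L_w$ preserves finite products, since the maps defining it are stable under products with smooth schemes. Nullification with respect to $S^{w+c,w}$ preserves $c$-connective spaces \cite[\S3.1]{ABH}. By the criterion just given, it agrees on them with $L_w$, for $c\ge1$. Thus $L_w$ preserves connectivity, and the class denoted $O(S^{w+c,w})$ in \cite{ABH} consists of the $w$-effective $c$-connective spaces.

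\smallskip\noindent{\bf (R3)} (Asok-Bachmann-Hopkins \cite[\S3.2, theorem 1 and \S6]{ABH}.) (a) If $E$ is a $w$-effective $1$-connective spectrum, then $\Omega^\infty E$ is $w$-effective. (b) If $X$ is $w$-effective and $c$-connective, with $w,c\ge2$, then the fiber of $X\to QX$ is $2w$-effective and $\min(2c-1,w+c-1)$-connective. In particular, it is $(c+1)$-connective.

\smallskip\noindent{\bf (R4)} (Voevodsky \cite[\S3]{VoevEM}.) Let $w\ge1$. (a) For a prime field $\Lambda$, the motive $\tilde M(K(\ZZ(w),2w))\otimes\Lambda$ is a direct sum of motives $\Lambda(v)[2v+i]$ with $v\ge w$ and $i\ge0$; see \cite[corollary 3.28]{VoevEM} and \cite[theorem 3.2]{HKO}. (b) $\Re K(\ZZ(w),2w)\simeq K(\ZZ,2w)$. (c) For $a>w$, $M(K(\ZZ(w),a))\otimes\QQ$ is the symmetric algebra on $\QQ(w)[a]$. The last two statements come from the motivic Dold-Thom theorem.

\smallskip\noindent{\bf (R5)} (Levine \cite[theorem 7.1]{LevineComp}.) If $k\subset\CC$ is algebraically closed and $E$ is an $m$-effective torsion spectrum, then $\pi_{i,m}(E)(k)\to\pi_i\Re E$ is an isomorphism for all $i$.

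\subsection{Fiber sequences}

\begin{lem}\label{lem:Bar}
Let $F\to X\to B$ be a fiber sequence with $B$ connected, and put $H=\Omega B$.\\
1. $\Sigma^\infty X$ has a natural exhaustive increasing filtration with layers $\Sigma^\infty F$ and $\Sigma^j\Sigma^\infty(F_+\wedge H^{\wedge j})$, $j\ge1$. The spectrum $\Sigma^\infty(B/X)$ has one with layers $\Sigma^{j+1}\Sigma^\infty(F\wedge H^{\wedge j})$, $j\ge0$.\\
2. $\Re F\to\Re X\to\Re B$ is a fiber sequence.\\
3. If $F$ is $w$-effective, then $X\to B$ is an $L_w$-equivalence.
\end{lem}

\begin{proof}
The map $X\to B$ is the map of bar constructions $|F\times H^\bullet|\to|H^\bullet|$. This holds in Nisnevich sheaves, hence in motivic spaces. The skeletal filtrations give (1). Both $\Re$ and $L_w$ are left adjoints which preserve finite products, and this gives (2) and (3).
\end{proof}

\begin{lem}\label{lem:Eff}
1. The functors $f_{<w}\Sigma^\infty$ and $\tau_{\le w}\Re$ invert $L_w$-equivalences. In particular, if $X$ is $w$-effective, then $\Sigma^\infty X$ is $w$-effective and $\Re X$ is $w$-connected.\\
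2. If $X$ is simply connected and $w$-effective, then $\Omega X$ is $w$-effective.\\
3. If $E$ is a $1$-connective spectrum, then $L_w\Omega^\infty E\simeq\Omega^\infty f_{<w}E$.
\end{lem}

\begin{proof}
Both functors in (1) are left adjoints which invert the maps $S^{w+1,w}\times U\to U$. For (2), $L_w\Omega X$ is a connected group. Its classifying space is $L_w$-local by the criterion above, and $X\to BL_w\Omega X$ is an $L_w$-equivalence. So $BL_w\Omega X\simeq*$. For (3), the space $\Omega^\infty f_{<w}E$ is connected and $L_w$-local, and $\Omega^\infty f_wE$ is $w$-effective by (R3)(a). Now apply lemma~\ref{lem:Bar}(3).
\end{proof}

\begin{Def}\label{Def:Adm}
A connected motivic space is {\em tame} if it has a map to some $K(\ZZ^r(1),a)$, with $r\ge0$ and $a\ge2$, whose fiber is simply connected and $2$-effective. A space is {\em admissible} if it is the fiber of a map $Y'\to Y$ of tame spaces with $Y$ simply connected.
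\end{Def}

Taking $Y=*$ shows that tame spaces are admissible. The next result is a variant of the refined Whitehead towers of \cite[\S4]{ABH}.

\begin{prop}\label{prop:Tame}
Let $X$ be tame. Then $L_1X\simeq*$ and $L_2X=\Omega^\infty\sigma_1$, with $\sigma_1=\Sigma^{a,1}H\ZZ^r$. For $w\ge2$, the space $f_wX$ is simply connected and $w$-effective, and $s_wX\simeq\Omega^\infty\sigma_w$, with $\sigma_w=s_w\Sigma^\infty f_wX$. For all $w\ge1$, $L_{w+1}X$ is the fiber of a map $L_wX\to\Omega^\infty\Sigma\sigma_w$.
\end{prop}

\begin{proof}
The assertions on $L_1X$, $L_2X$ and $f_2X$ follow from lemma~\ref{lem:Bar}(3) and (R3)(a). Let $w\ge2$, and put $B=L_wX$ and $F=f_wX$. Assume that $F$ is simply connected and $w$-effective, and that the lower slices are as stated.

We first check that $\Sigma^\infty\Omega B$ is $1$-effective. The fiber $B'$ of $B\to L_2X$ is built from the $s_vX$ with $2\le v<w$, so it is simply connected and $2$-effective. Apply lemmas~\ref{lem:Bar}(1) and \ref{lem:Eff} to the fiber sequence $\Omega B\to\Omega L_2X\to B'$. They show that $\Omega B\to\Omega L_2X$ induces an equivalence on $f_{<2}\Sigma^\infty$. Since $\Omega L_2X$ is either $\G_m^r$ or a $1$-effective space, the claim follows.

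By lemma~\ref{lem:Bar}(1), the map $\Sigma F\to B/X$ therefore induces an equivalence on $f_{<w+1}\Sigma^\infty$. So the canonical map $\Sigma F\to\Omega^\infty\Sigma\sigma_w$ extends over $B/X$. Let $B_1$ be the fiber of the resulting map $B\to\Omega^\infty\Sigma\sigma_w$. It is connected and $L_{w+1}$-local. The map $X\to B$ lifts to $B_1$, and the fiber of the lift is $F_1=\fib(F\to\Omega^\infty\sigma_w)$. There is a fiber sequence
\[
\fib(F\to QF)\to F_1\to\Omega^\infty f_{w+1}\Sigma^\infty F.
\]
By (R3), both ends are simply connected and $(w+1)$-effective. By lemma~\ref{lem:Bar}(3), so is $F_1$, and $B_1=L_{w+1}X$. This completes the induction.
\end{proof}

\begin{prop}\label{prop:Adm}
Let $X=\fib(Y'\to Y)$ be admissible and let $w\ge1$. Then $f_wX$ is $w$-effective and $L_wX\simeq\fib(L_wY'\to L_wY)$. Moreover, $L_wX$ is obtained from a point in finitely many steps, each of which takes the fiber of a map to $\Omega^\infty E$, for $E$ a $2$-connective $v$-slice with $1\le v<w$.
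\end{prop}

\begin{proof}
The space $\fib(L_wY'\to L_wY)$ is connected and $L_w$-local. The map from $X$ to it has fiber $\fib(f_wY'\to f_wY)$, which in turn maps to $f_wY'$ with fiber $\Omega f_wY$. So the first two assertions follow from lemmas~\ref{lem:Eff}(2) and \ref{lem:Bar}(3). For the last, put $P_v=\fib(L_wY'\to L_vY)$. Then $P_1=L_wY'$ has the required form by proposition~\ref{prop:Tame}, $P_{v+1}$ is the fiber of a map $P_v\to s_vY$, and $P_w=L_wX$. The slices $\sigma_v$ of $Y$ are $2$-connective because $Y$ is simply connected.
\end{proof}

\begin{exs}\label{exs:Adm}
1. Simply connected $2$-effective spaces are tame. This covers $S^{a,n}$ for $n\ge2$ and $a\ge n+2$.

2. The fiber sequences $\SL_{n-1}\to\SL_n\to S^{2n-1,n}$ show that $\SL_n$ is $2$-effective. Hence $B\SL_n$ is simply connected and $2$-effective. If $P$ is ${\rm GL}_n$ or a parabolic subgroup of $\SL_n$, the determinants of the diagonal blocks give a map $BP\to B\G_m^r$ whose fiber is a product of spaces $B\SL_{n_i}$. So $BP$ is tame. It follows that the Stiefel varieties and the flag varieties of $\SL_n$ are admissible. In particular, so are $S^{3,2}$ and $S^{2,1}=\PP^1$.

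3. The spheres $S^{a,1}$, $a\ge3$, are tame. Indeed, put $K_a=K(\ZZ(1),a)$, and let $F_a$ be the fiber of the canonical map $S^{a,1}\to K_a$. This map is surjective on $\pi_{a-1}$, the only nonzero homotopy sheaf of $K_a$, so $F_a$ is $(a-1)$-connective. The space $F_2=\A^2\setminus\{0\}$ is $2$-effective. Suppose that $F_a$ is $2$-effective, so that $S^{a,1}\to K_a$ is an $L_2$-equivalence. Now $F_{a+1}$ is the pushout of the projection and the multiplication
\[
K_a\leftarrow S^{a,1}\times K_a\to K_a.
\]
It is thus $L_2$-equivalent to the join $K_a*K_a$, hence to $S^{a,1}*S^{a,1}=S^{2a+1,2}$, hence to a point.

4. By (1) and (3), $\Omega S^{2n+1,n}$ is admissible for all $n\ge1$.
\end{exs}

\begin{lem}\label{lem:Slices}
1. For a Tate slice $\sigma$, the map $\Re\Omega^\infty\sigma\to\Omega^\infty\Re\sigma$ is an equivalence.\\
2. For $w\ge2$, $\Omega^\infty$ is fully faithful on $1$-connective $w$-slices.\\
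3. For $w\ge1$, the functor $A\mapsto K(A(w),2w)$ is fully faithful on free abelian groups of finite rank.
\end{lem}

\begin{proof}
For $\sigma=\Sigma^{2w,w}H\ZZ$, both sides of (1) are $K(\ZZ,2w)$ by (R4)(b). The map is onto on $\pi_{2w}$, as one sees from the unit $S^{2w,w}\to\Omega^\infty\sigma$. By lemma~\ref{lem:Bar}(2), the assertion passes to all $\Sigma^{a,w}H\ZZ$ with $a>w$, and then to finite extensions of these. This proves (1).

For (2), it suffices to show that the counit $s_w\Sigma^\infty\Omega^\infty\sigma\to\sigma$ is an equivalence. Lemma~\ref{lem:Bar}(1), with $F=*$ and $B=\Omega^\infty\Sigma\sigma$, allows us to replace $\sigma$ by $\Sigma\sigma$. So let $\sigma$ be $2$-connective. Then $K=\Omega^\infty\sigma$ is tame and $K=s_wK$. By the proof of proposition~\ref{prop:Tame}, the unit $K\to\Omega^\infty s_w\Sigma^\infty K$ is an equivalence. Hence $\Omega^\infty$ inverts the counit, and $\Omega^\infty$ is conservative on connective effective spectra.

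The counit is also an equivalence for $\sigma=\Sigma^{2,1}HA$, as $\Omega^\infty\sigma$ is a product of copies of $\PP^\infty$. Finally, $s_0\mS=H\ZZ$ gives $\Map(HA,HA')=\Hom(A,A')$. This proves (3).
\end{proof}

\subsection{Spheres}

\begin{lem}\label{lem:FirstUnstable}
Let $X=S^{a,n}$ with $a>n\ge1$.\\
1. If $n\ge2$, then $X\to QX$ is an $L_{2n}$-equivalence. Thus, for $1\le j<n$, we have $\pi_i\Re s_{n+j}X\cong\pi_{i-a}\Re s_j\mS$. These groups are finite and almost all zero.\\
2. Suppose that $a\ge n+2$. Let $r=1$ and $A=\ZZ$, or, if $a$ is odd, let $r=2$ and $A=\ZZ/2$. Then there is a fiber sequence
\[
K(A,2a-1)\to\Re s_{2n}S^{a,n}\to\Omega^r\Re s_{2n}S^{a+r,n},
\]
and $\Re s_{2n}S^{a+r,n}$ is $r$-connected.
\end{lem}

\begin{proof}
For $a\ge n+2$, the first assertion of (1) follows from (R3)(b). If $a=n+1$, we factor the map as $X\to\Omega\Sigma X\to\Omega Q\Sigma X$. The second map has $2n$-effective fiber, by (R3)(b) and lemma~\ref{lem:Eff}(2). For the first, note that $X$ is the suspension of $\G_m^{\wedge n}$. So the $j$th stage of the James construction is obtained from the preceding one by attaching a cone on the $j$-fold join of $\G_m^{\wedge n}$. This join is $S^{jn+j-1,jn}$, which is $2n$-effective for $j\ge2$. Thus both maps are $L_{2n}$-equivalences. The rest of (1) follows from (R1) and lemmas~\ref{lem:Eff}(3) and \ref{lem:Slices}(1).

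For (2), put $Y=\Omega^r\Sigma^rX$ and $F=\fib(X\to Y)$. By examples~\ref{exs:Adm} and lemma~\ref{lem:Eff}(2), the spaces $X$ and $\Omega^i\Sigma^rX$, $0\le i\le r$, are tame and simply connected, and $L_2X\simeq L_2Y$. Proposition~\ref{prop:Adm} shows that $F$ is $2$-effective, and gives a fiber sequence
\[
s_{2n}F\to s_{2n}X\to s_{2n}Y\simeq\Omega^rs_{2n}\Sigma^rX.
\]
Also, $F$ is simply connected by the simplicial suspension theorem, and $s_{2n}\Sigma^rX$ is $r$-connected since $L_w$ preserves connectivity.

The filtration of James and May on $\Sigma^\infty(Y/X)$ has layers $\Sigma^\infty(C_r(j)_+\wedge_{\Sigma_j}X^{\wedge j})$, $j\ge2$, where $C_r(j)$ is the space of $j$ distinct ordered points in ${\mathbb R}^r$. The $j$th layer is $jn$-effective. The layer $j=2$ is $\Sigma^\infty X^{\wedge2}$ if $r=1$. If $r=2$, it is the cofiber of $1-\theta$ on $\Sigma^\infty X^{\wedge2}$, where $\theta$ exchanges the factors. On $s_{2n}\Sigma^\infty X^{\wedge2}=\Sigma^{2a,2n}H\ZZ$, the map $\theta$ acts by $(-1)^a$. So $\Sigma^\infty(Y/X)$ is $2n$-effective, with lowest slice $\Sigma^{2a,2n}HA$.

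If $F$ is $v$-effective, lemma~\ref{lem:Bar}(1) gives $\Sigma s_v\Sigma^\infty F\simeq s_v\Sigma^\infty(Y/X)$. By proposition~\ref{prop:Tame} and induction on $v\ge2$, we conclude that $F$ is $2n$-effective and $s_{2n}F=K(A(2n),2a-1)$. It remains to apply $\Re$.
\end{proof}

\begin{lem}\label{lem:Conv}
Let $k\subset\CC$ be algebraically closed, and let $X$ be as in theorem~\ref{thm:Main}. If $w>n$ and $0\le m\le i\le w$, then $\pi_{i,m}(f_wX)(k)=0$.
\end{lem}

\begin{proof}
If $X=S^{3,2}\simeq\SL_2$, put $Y=B\SL_2$, so that $f_wX=\Omega f_wY$. Otherwise put $Y=X$. In either case $Y$ is tame and simply connected, and it suffices to show that $\pi_{i,m}(f_wY)(k)=0$ for $m\le w$ and $m\le i\le w+1$.

The space $K=L_{n+1}Y$ is $K(\ZZ(2),4)$ in the first case and $K(\ZZ(n),a)$ in the second. By (R4)(c), the map $Y\to K$ is an equivalence on rational motives. Here we use that the Chow ring of $B\SL_2$ is $\ZZ[c_2]$, respectively that $a$ is odd. Put $N=\tilde M(f_{n+1}Y)\otimes\QQ$. By lemma~\ref{lem:Bar}(1), the zero motive has a filtration with layers $N\otimes\tilde M(\Omega K)^{\otimes j}[j+1]$, $j\ge0$. Since $\Omega K$ is connected, it follows that $N$ is $(c+1)$-connective whenever it is $c$-connective. Hence $N=0$. As $-1$ is a square in $k$, we have $\mS\otimes\QQ=H\QQ$ \cite[\S16]{CD}. So $\Sigma^\infty f_{n+1}Y$ is torsion.

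Suppose that $\Sigma^\infty Z$ is torsion, and that $Z'$ is the fiber of a map $Z\to\Omega^\infty E$, with $E$ torsion and $2$-connective. We claim that $\Sigma^\infty Z'$ is torsion. The stalks of $H=\Omega^\infty\Sigma^{-1}E$ are connected infinite loop spaces with torsion homotopy groups, so they are rationally acyclic. Thus $\Sigma^\infty H$ is torsion, and the claim follows from lemma~\ref{lem:Bar}(1).

By the claim and proposition~\ref{prop:Tame}, $\Sigma^\infty f_wY$ is torsion for all $w>n$. Put $Z_0=f_wY$ and $Z_{j+1}=\fib(Z_j\to QZ_j)$. By the claim and (R3)(b), each $Z_j$ is $w$-effective and $(j+2)$-connective, and $\Sigma^\infty Z_j$ is torsion. For $i$ and $m$ in our range, (R5) and (R1) give
\[
\pi_{i,m}(QZ_j)(k)=\pi_i\Re\Sigma^\infty Z_j=0.
\]
So $\pi_{i,m}(Z_j)(k)\to\pi_{i,m}(Z_0)(k)$ is onto for every $j$. By (R2), its source vanishes for large $j$.
\end{proof}

\section{Descent along algebraic cobordism}\label{sec:Descent}
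In this section we prove the following result. It needs no hypothesis on the motive of $X$.

\begin{prop}\label{prop:Descent}
If $X$ is admissible, then $L_wX\to\Tot L_wG^{\bullet+1}X$ is an equivalence for all $w\ge1$.
\end{prop}

As in the work of Bousfield and Kan on nilpotent spaces \cite{BK}, we argue by induction over principal fibrations. Effectivity plays the role that connectivity has there.

Fix $w$. Let $\sC$ be the category of bounded below $1$-effective spectra $E$ with $f_wE=0$. It has the product $E\otimes E'=f_{<w}(E\wedge E')$. Every product of $w$ factors vanishes, and for $v<w$ we have
\begin{equation}\label{eqn:Gain}
f_{<v+1}(E\otimes E')\simeq f_{<v+1}(f_{<v}E\otimes f_{<v}E').
\end{equation}

By a {\em diagram} we mean a coaugmented cosimplicial object $Z^{-1}\to Z^\bullet$. It is a {\em limit diagram} if $Z^{-1}\simeq\Tot Z^\bullet$. It is {\em split} if it admits extra codegeneracies. Split diagrams are limit diagrams, and every functor preserves them. Constant diagrams are split.

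Let $\sN$ be the smallest class of diagrams in $\sC$ which contains the uniformly bounded below split diagrams and is closed under shifts and cofibers. Its members are uniformly bounded below limit diagrams. The class $\sN$ is stable under $\otimes$, under the functors $f_{<v}$, and under $f_{<w}(\MGL\wedge-)$. Indeed, these operations are exact in each variable and preserve the generating diagrams.

For a diagram $Z$ of $1$-effective spaces, put $h(Z)=f_{<w}\Sigma^\infty Z$. We call $Z$ {\em good} if $h(Z)$ lies in $\sN$.

\begin{lem}\label{lem:Good}
Let $F\to X\to B$ be a fiber sequence of diagrams of $1$-effective spaces, with $B$ termwise simply connected, and put $H=\Omega B$.\\
1. If $H$ is good, then $F$ is good if and only if $X$ is good.\\
2. $H$ is good if and only if $B$ is good.
\end{lem}

\begin{proof}
The terms of $H$ are $1$-effective by lemma~\ref{lem:Eff}(2). By lemma~\ref{lem:Bar}(1), $h(X)$ has a finite filtration with layers $h(F)$ and
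\[
\Sigma^j\bigl(h(H)^{\otimes j}\oplus h(F)\otimes h(H)^{\otimes j}\bigr),\qquad1\le j<w.
\]
So if $H$ and $F$ are good, then $X$ is good. Suppose that $H$ and $X$ are good. We have $f_{<1}h(F)=0$. If $f_{<v}h(F)$ lies in $\sN$, then by \eqref{eqn:Gain}, $f_{<v+1}$ carries each layer with $j\ge1$ into $\sN$. Hence $f_{<v+1}h(F)$ lies in $\sN$. Induction on $v$ proves (1).

For (2), take $F=*$. Then $h(B)$ has layers $\Sigma^jh(H)^{\otimes j}$, $j\ge1$. One implication is clear. The other follows by the same induction, applying \eqref{eqn:Gain} to the layers with $j\ge2$.
\end{proof}

\begin{lem}\label{lem:GoodG}
1. If $E\in\sN$ is termwise $1$-connective, then $\Omega^\infty E$ is good.\\
2. If $Z$ is good, then $GZ$ is good and $L_wGZ$ is a limit diagram.
\end{lem}

\begin{proof}
The terms of $\Omega^\infty E$ are $1$-effective by (R3)(a). By lemma~\ref{lem:Good}(2), it suffices to show that $\Omega^\infty\Sigma^mE$ is good for $m\gg0$. The diagrams $E\in\sN$ with this property include the split ones and are closed under shifts. They are also closed under cofibers. Indeed, a cofiber sequence $E'\to E\to E''$ of $1$-connective diagrams gives a fiber sequence $\Omega^\infty E\to\Omega^\infty E''\to\Omega^\infty\Sigma E'$, to which lemma~\ref{lem:Good}(1) applies. This proves (1).

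By lemma~\ref{lem:Eff}, we have $L_wGZ=\Omega^\infty f_{<w}(\MGL\wedge h(Z))$ and $h(GZ)=h(L_wGZ)$. So (2) follows from (1).
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:Descent}]
Call a $1$-effective space $Y$ {\em complete} if $L_wY\simeq\Tot L_wG^{\bullet+1}Y$. By lemma~\ref{lem:Eff}, $G$ preserves $L_w$-equivalences of connected spaces. So it suffices to show that $L_wX$ is complete.

Let $\sI$ be the class of spaces $\Omega^\infty E$, where $E\in\sC$ is a $1$-connective $\MGL$-module. This class is closed under finite products. For $I\in\sI$ the diagram $I\to G^{\bullet+1}I$ is split, so $I$ is complete.

Let $Y'$ be a $1$-effective $L_w$-local space such that $Y'\times I$ is complete for all $I\in\sI$. The point is an example. Let $Y$ be the fiber of a map $Y'\to K=\Omega^\infty E$, where $E$ is a $2$-connective $v$-slice with $1\le v<w$. Then $Y$ is $1$-effective and $L_w$-local, and $K\in\sI$ by (R1). In view of proposition~\ref{prop:Adm}, it remains to show that $Y\times I$ is complete for all $I\in\sI$.

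Let $D$ be the split diagram $[j]\mapsto E\wedge[j]_+=E^{\oplus(j+1)}$, with $D^{-1}=0$. Let $D'$ be the fiber of the sum map from $D$ to the constant diagram $E$. Then $D'\in\sN$. Its terms are $\Sigma^{-1}E$ in degree $-1$ and $E^{\oplus j}$ in degree $j\ge0$. Define a diagram of spaces by
\[
Z=\fib\bigl(Y'\times I\to K\to\Omega^\infty\Sigma D'\bigr).
\]
It is a limit diagram, with $Z^{-1}=Y\times I$. For $j\ge0$ the sum map has a section, so $Z^j\simeq Y'\times I\times K^j$, which is complete. By lemmas~\ref{lem:GoodG}(1) and \ref{lem:Good}(1), $Z$ is good.

Consider $L_wG^{i+1}Z^j$ for $i,j\ge-1$. For fixed $i\ge-1$, it is a limit diagram in $j$, by lemma~\ref{lem:GoodG}(2) and induction. For fixed $j\ge0$, it is a limit diagram in $i$. Interchanging the two limits, we see that it is also a limit diagram in $i$ for $j=-1$. Thus $Y\times I$ is complete.
\end{proof}

\section{The infinite loop spaces of algebraic cobordism}\label{sec:Wilson}

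\begin{prop}\label{prop:Wilson}
Let $E$ be a free module and put $W=\Omega^\infty E$.\\
1. The natural map $\Re W\to\Omega^\infty\Re E$ is an equivalence, and $\Re L_wW\simeq\tau_{<2w}\Re W$.\\
2. $W$ is pure.\\
3. If $X$ is pure, then $\MGL\wedge X$ is free.
\end{prop}

Part (2) is the Wilson space hypothesis. Voevodsky's theorem will show that the slices of $M(W)$ involve only motives $\Lambda(w)[2w+i]$ with $i\ge0$. To exclude $i>0$, we use the smoothness of the Hilbert scheme of finite local complete intersections.

Fix a prime field $\Lambda$, and write $M_\Lambda=M\otimes\Lambda$. Consider the following property of an $H\Lambda$-module $N$.
\begin{enumerate}
\item[(P)] For $w\ge0$ and $i>0$, every map $N\to\Lambda(w)[2w+i]$ induces zero on $\Hom(\Lambda(w)[2w+i],s_w(-))$.
\end{enumerate}
The motive of a smooth scheme $U$ has this property, because $H^{2w+i}(U,\Lambda(w))=0$ for $i>0$. The property passes to retracts. It also passes to filtered colimits, since $s_w$ preserves these and $\Lambda(w)$ is compact.

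\begin{lem}\label{lem:Hilb}
For $n\ge0$, the motive $M_\Lambda(\Omega^\infty\Sigma^{2n,n}\MGL)$ has property {\rm(P)}.
\end{lem}

\begin{proof}
The spectrum $\Sigma^{2n,n}\MGL$ is a retract of $\MGL\wedge\PP^n_+$, so we may work with the latter. For a scheme $U$, let $\sF(U)$ be the groupoid of finite syntomic $U$-schemes $Z$ equipped with a map $Z\to\PP^n$. It is a commutative monoid under disjoint union. Put $\sF'(U)=|\sF(U\times\Delta^\bullet)|$. By a theorem of Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite[\S\S3.3, 3.4]{EHKSY}, $\Omega^\infty(\MGL\wedge\PP^n_+)$ is the motivic localization of the group completion of $\sF'$.

The presheaf of closed embeddings of a finite scheme into $\A^\infty$ is $\A^1$-contractible on affine schemes \cite[\S3.5]{EHKSY}. So $\sF$ is motivically equivalent to the colimit over $m$ of the schemes classifying a finite syntomic $Z\subset\A^m$ together with a map $Z\to\PP^n$. These schemes are smooth, being Weil restrictions of $\PP^n$ over the smooth Hilbert schemes of finite local complete intersections. Hence $M_\Lambda(\sF)$ has property (P).

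Let $x\in\sF(k)$ be the point $(1:\ldots:1)$ of $\PP^n$. We claim that for each henselian local ring $R$ of a smooth scheme, every element of $\pi_0\sF'(R)$ is a summand of a multiple of $x$. Granting this, the group completion theorem \cite{MS} applies on Nisnevich stalks. It shows that the motive of the group completion is the colimit of $M_\Lambda(\sF)\to M_\Lambda(\sF)\to\ldots$ under addition of $x$. This proves the lemma.

To prove the claim, we may assume that $Z$ is local. Then $Z\to\PP^n$ lands in a standard affine chart, so it is $\A^1$-homotopic to the constant map with value $(1:\ldots:1)$. We give all schemes below this constant map. Embed $Z$ in $\operatorname{Spec}R[t_1,\ldots,t_m]$, with ideal $J$. Choose $u_1,\ldots,u_m\in J$ lifting a basis of $J/J^2$, and monic polynomials $p_i(t_i)\in J$. For large $N\ge2$, the polynomial $g_i=u_i+p_i(t_i)^N$ has leading form $t_i^{d_i}$, where $d_i=N\deg p_i$. So $V(g_1,\ldots,g_m)$ is finite syntomic over $R$. Since $J=(g_1,\ldots,g_m)+J^2$, it contains $Z$ as an open and closed subscheme. Now interpolate linearly between $g_i$ and $\prod_{j=1}^{d_i}(t_i-j)$. The leading forms do not change, so we obtain a finite syntomic scheme over $\A^1_R$. It joins $V(g_1,\ldots,g_m)$ to $(d_1\cdots d_m)x$.
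\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:Wilson}]
By (R1) and lemma~\ref{lem:Eff}(3), we have $L_wW=\Omega^\infty f_{<w}E$, and $s_wW$ is a finite product of copies of $K(\ZZ(w),2w)$. Lemmas~\ref{lem:Slices}(1) and \ref{lem:Bar}(2) give, by induction,
\[
\Re L_wW\simeq\Omega^\infty\Re f_{<w}E=\Omega^\infty\tau_{<2w}\Re E.
\]
As $\Re f_wW$ is $w$-connected, (1) follows.

For (2), note that $W$ is a filtered colimit of finite products of the $n$-effective spaces $\Omega^\infty\Sigma^{2n,n}\MGL$. So we may assume that $E=\Sigma^{2n,n}\MGL$. We proceed in three steps.

\smallskip\noindent{\em Step 1.} Let $\sV_w$ be the class of $w$-effective $w$-connective $H\Lambda$-modules. Let $\sT_w$ be generated under colimits and extensions by $\sV_w$ and the $\Lambda(j)[2j]$, $j\ge0$, and let $\sT=\bigcap_w\sT_w$. Checking on generators gives two facts:
\begin{enumerate}
\item[(a)] If $N\in\sT_w$ and $N'\in\sT\cap\sV_1$, then $N\otimes N'\in\sT_{w+1}$.
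\item[(b)] If $N\in\sT$, then $f_wN\in\sV_w$, and $s_wN$ is a sum of motives $\Lambda(w)[2w+i]$ with $i\ge0$.
\end{enumerate}
For (b) we use that $V\mapsto V(w)[2w]$ is fully faithful on the derived category of $\Lambda$.

We claim that $M_\Lambda(W)\in\sT$. Assume that $M_\Lambda(L_vW)\in\sT$, as is the case for $v=1$, and put $N=M_\Lambda(L_{v+1}W)$. Apply lemma~\ref{lem:Bar}(1) to $L_{v+1}W\to L_vW\to\Omega^\infty\Sigma s_vE$. It shows that the fiber of $N\to M_\Lambda(L_vW)$ has a filtration with layers
\[
N\otimes\tilde M_\Lambda(s_vW)^{\otimes j}[j-1],\qquad j\ge1.
\]
By (R4)(a), $\tilde M_\Lambda(s_vW)$ lies in $\sT\cap\sV_1$. So by (a), $N\in\sT_w$ implies $N\in\sT_{w+1}$. Since $N\in\sT_0$, we get $N\in\sT$. Thus all the $M_\Lambda(L_vW)$ lie in $\sT$. Next, $\tilde M_\Lambda(\Omega^\infty f_vE)\in\sV_v$ by (R1) and (R3)(a). The same filtration, for $W\to L_vW\to\Omega^\infty\Sigma f_vE$, then shows that $M_\Lambda(W)\in\sT_v$ for every $v$.

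\smallskip\noindent{\em Step 2.} Put $N=M_\Lambda(W)$. We show by induction on $w$ that $s_wN$ is a sum of copies of $\Lambda(w)[2w]$. Assume this in all weights $j<w$. Each map $f_jN\to s_jN$ with $j<w$ then splits, since $\Hom(\Lambda(j)[2j],f_{j+1}N[1])=0$ by connectivity. So $f_wN\to N$ has a retraction. If $s_wN$ had a summand $\Lambda(w)[2w+i]$ with $i>0$, the composite
\[
N\to f_wN\to s_wN\to\Lambda(w)[2w+i]
\]
would be split surjective on $s_w$. This contradicts lemma~\ref{lem:Hilb}.

\smallskip\noindent{\em Step 3.} Now put $N=M(W)$. It is an extension of $N\otimes\QQ$ by $N\otimes\QQ/\ZZ[-1]$. So step 1, applied to all prime fields, shows that $f_wN$ is $(w-1)$-connective, and that $s_wN=V_w(w)[2w]$ for a complex of abelian groups $V_w$.

Let $C=\Re N$, the chain complex of $\Re W$. By steps 1 and 2, $C\otimes\Lambda$ has even homology, and $\Re f_wN\otimes\Lambda$ is its $2w$-connective cover, for every $\Lambda$. By (1), the homology groups of $C$ are finitely generated, so they are free and concentrated in even degrees. Since $\Re f_wN$ is $(2w-1)$-connective, it maps to $\tau_{\ge2w-1}C=\tau_{\ge2w}C$. This map is an equivalence, because it becomes one over every $\Lambda$. Hence $V_w=H_{2w}(C)$ is free of finite rank.

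As $f_{w+1}N$ is $w$-connective, each map $f_wN\to s_wN$ splits. The resulting map $\bigoplus_ws_wN\to N$ has a cofiber which is $c$-connective for all $c$. So it is an equivalence, and (2) is proved.

\smallskip
For (3), each $s_j\MGL\wedge X$ is a sum of spectra $\Sigma^{2v,v}H\ZZ$, so $\pi_{2w-1,w}(s_j\MGL\wedge X)(k)=0$. Since $f_j\MGL\wedge X$ is $j$-connective, it follows that $\pi_{2w-1,w}(f_1\MGL\wedge X)(k)=0$. Therefore a basis of $H\ZZ\wedge X$ lifts to $\MGL\wedge X$. We obtain a map from a free module to $\MGL\wedge X$, whose cofiber $D$ satisfies $H\ZZ\wedge_\MGL D=0$. So $D\simeq f_1\MGL\wedge_\MGL D$. As $D$ is bounded below and $f_1\MGL$ is $1$-connective, $D=0$.
\end{proof}

\section{Resolutions of odd spheres}\label{sec:Res}
This section is purely topological. The first lemma is an instance of Bousfield's principle that a completion may be computed from any weak resolution \cite{Bousfield}. The proposition after it is closely related to the $E_2$-term calculations of \cite{BCM, BCR}. We include proofs because we need the whole spectral sequence, with integral coefficients.

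Call a space {\em torsion-free} if it is simply connected and its homology groups are free of finite rank. We use Wilson's theorem \cite{Wilson, RW}: the spaces $\Omega^\infty\Sigma^j\MU$, $j\ge2$, are torsion-free, and for even $j$ their cohomology with coefficients in $\ZZ_{(\ell)}$ is polynomial on even generators, for each prime $\ell$.

A {\em resolution} of a torsion-free space $Z$ is a coaugmented cosimplicial space $Z\to Z^\bullet$ with two properties. Each $Z^j$ is torsion-free and is the infinite loop space of an $\MU$-module, and the complex $0\to\tilde H_*Z\to\tilde H_*Z^0\to\tilde H_*Z^1\to\ldots$ is exact.

\begin{lem}\label{lem:Res}
Let $Z\to Z^\bullet$ be a resolution. Then $Z^\bullet$ and $G^{\bullet+1}Z$ are joined by maps of cosimplicial spaces inducing isomorphisms on all groups $\pi^s\pi_t$. In particular, the Bousfield-Kan spectral sequence of $Z^\bullet$ is $E_r(Z)$ for $r\ge2$.
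\end{lem}

\begin{proof}
Both map to the diagonal of the bicosimplicial space $G^{i+1}Z^j$. For fixed $j$, the diagram $Z^j\to G^{\bullet+1}Z^j$ is split. By the Eilenberg-Zilber theorem, it remains to show that $\pi_*G^{i+1}Z\to\pi_*G^{i+1}Z^\bullet$ is a quasi-isomorphism for fixed $i\ge0$.

The complex $0\to\widetilde{\MU}_*Z\to\widetilde{\MU}_*Z^0\to\ldots$ consists of free $\MU_*$-modules of finite type. Its reduction modulo the augmentation ideal is the homology complex, which is split exact. By the graded Nakayama lemma, the first map is split injective with free cokernel. Continuing in this way, we see that the complex is contractible. So $\widetilde{\MU}_*Z\to\widetilde{\MU}_*Z^\bullet$ is a cosimplicial homotopy equivalence.

Homotopy classes of maps between free $\MU$-modules correspond bijectively to $\MU_*$-linear maps. With Wilson's theorem, this shows that $\sG(\pi_*E)=\widetilde{\MU}_*\Omega^\infty E$ defines an endofunctor $\sG$ of the category of free $\MU_*$-modules of finite type on generators of degree $\ge2$. We have $\pi_*G^{i+1}V=\sG^i(\widetilde{\MU}_*V)$, naturally in the torsion-free space $V$. Every functor preserves cosimplicial homotopy equivalences, so the lemma follows.
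\end{proof}

\begin{prop}\label{prop:Odd}
Let $1\le m<n$ and $Z=\SU(n)/\SU(m)$, and let $F^\bullet$ be the fiber of $G^{\bullet+1}B\SU(m)\to G^{\bullet+1}B\SU(n)$.\\
1. This map is termwise injective on homotopy groups, and $Z\to F^\bullet$ is a resolution.\\
2. $\Omega Z\to\Omega F^\bullet$ is a resolution. Hence $E_r^{s,t-1}(\Omega Z)\cong E_r^{s,t}(Z)$, as spectral sequences, for $r\ge2$.\\
3. Let $a\ge2$. The groups $E_2^{s,t}(S^a)$ are finitely generated. They are infinite exactly for $(s,t)=(0,a)$ and, if $a$ is even, for $(s,t)=(1,2a)$.
\end{prop}

\begin{proof}
For $s\ge0$, put $Y'_s=G^sB\SU(m)$, $Y_s=G^sB\SU(n)$ and $F_s=\fib(Y'_s\to Y_s)$. Thus $F_0=Z$ and $F_{s+1}=F^s$. Suppose that $H_*Y'_s\to H_*Y_s$ is split injective, as it is for $s=0$. Then $\MU\wedge Y_s\simeq(\MU\wedge Y'_s)\oplus C_s$, where $C_s$ is free on even classes of degree $\ge4$. So $Y'_{s+1}\to Y_{s+1}$ is the inclusion of a factor, and $F_{s+1}\simeq\Omega^\infty\Sigma^{-1}C_s$. By induction this holds for all $s$. For (1) and (2), only the exactness of the homology complexes remains to be checked. We may check it in cohomology with coefficients in $\ZZ_{(\ell)}$.

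The map $H^*Y_s\to H^*Y'_s$ is a surjection of polynomial algebras on even generators. Let $P_s$ be the kernel of the induced map on indecomposables. The Eilenberg-Moore spectral sequence for $F_s$ starts with the exterior algebra on $\operatorname{Tor}_1=P_s$, so it collapses. Thus $H^*F_s$ is torsion-free, and its odd classes square to zero. Consequently $H^*F_s$ is naturally the exterior algebra on $P_s$, with degrees lowered by one. The Eilenberg-Moore spectral sequence for $\Omega F_s$ is then concentrated in even total degrees. So $H^*\Omega F_s$ has a natural filtration, finite in each degree, whose associated graded is the divided power algebra on $P_s$, with degrees lowered by two.

The diagram $Y_0\to Y_{\bullet+1}$ becomes split, as a diagram of $\MU$-modules, after smashing with $\MU$. Hence it becomes split after smashing with $H\ZZ$. So $H^*Y_{\bullet+1}\to H^*Y_0$ is a simplicial resolution by polynomial algebras, and its indecomposables compute the Andr\'e-Quillen homology of $H^*Y_0$ with coefficients in $\ZZ_{(\ell)}$. As $H^*Y_0$ is itself polynomial, they form a resolution of its indecomposables. The same holds for $Y'$. Therefore $P_{\bullet+1}\to P_0$ is a resolution of a free module by free modules, and so it is a simplicial homotopy equivalence. Applying the exterior and divided power functors proves the required exactness. With lemma~\ref{lem:Res}, this gives (1) and (2).

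In (3), finite generation is clear. The rational homotopy of a simply connected space with polynomial cohomology is dual to the indecomposables. For $a=2n-1$, take $m=n-1$. Then $\pi_*F^\bullet\otimes\QQ$ is dual to $P_{\bullet+1}\otimes\QQ$, up to a shift of degrees, and $P_0$ is spanned by $c_n$. For even $a$, the argument of the preceding paragraph shows that $E_2(S^a)\otimes\QQ$ is dual to the Andr\'e-Quillen homology of $\QQ[x]/(x^2)$, $|x|=a$, with coefficients in $\QQ$. This has one class for the generator and one for the relation.
\end{proof}

\end{document}
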